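\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage{longtable}
\usepackage{hyperref}

\title{Asymptotics of the largest covering radius of a well-rounded lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\norm}[1]{\left\| #1\right\|}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\maketitle

\begin{abstract}
\noindent Woods conjectured that the largest covering radius $N_d$ of a well-rounded unimodular lattice in $\R^d$ is $\sqrt d/2$. Regev, Shapira and Weiss disproved this and showed that $N_d\gg d/\sqrt{\log d}$, while the classical upper bound is $N_d\ll d$. We prove that their lower bound has the correct order; more precisely,
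$N_d=\frac12\max_{m}\big(m\gamma_{d-m}^{1-m/d}\big)^{1/2}+\mc{O}((\log d)^{7/2})$, where $\gamma_n$ is Hermite's constant. We also show that for large $d$ every extremal lattice is the orthogonal sum of a cubic lattice and a nearly densest lattice packing.
\end{abstract}

\section{Introduction}

Given a lattice $\Lambda\subset\R^d$, we write
\[\lambda(\Lambda):=\min_{v\in\Lambda\setminus\{0\}}|v|\quad\text{and}\quad \mu(\Lambda):=\max_{x\in\R^d}\min_{v\in\Lambda}|x-v|\]
for its \textit{minimum} and its \textit{covering radius}. Thus $\mu(\Lambda)$ is the radius of the largest open ball that $\Lambda$ avoids. The lattice is \textit{unimodular} if its covolume is $1$, and \textit{well-rounded} if its vectors of length $\lambda(\Lambda)$ span $\R^d$. Our subject is the quantity
\[N_d:=\max\{\mu(\Lambda)\mid \Lambda\subset\R^d\text{ well-rounded and unimodular}\}.\]
The example $\Z^d$ shows that $N_d\geq\sqrt d/2$.

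In \cite{woods}, Woods conjectured that $N_d=\sqrt d/2$ and completed the proof for $d\leq 6$. In \cite{mcmullen}, McMullen showed that the conjecture in all dimensions up to $d$ implies Minkowski's conjecture on products of $d$ inhomogeneous linear forms. Woods' conjecture was then verified for $d=7,8$ by Hans-Gill, Raka and Sehmi \cite{hrs7,hrs8}, and for $d=9,10$ by Kathuria and Raka \cite{kr9,kr10}. However, in \cite{rsw}, Regev, Shapira and Weiss showed that it fails for all $d\geq30$, and in \cite{chenxu}, Chen and Xu extended this to $d\geq24$. The counterexamples of \cite{rsw} are orthogonal sums of a dense lattice and a cubic lattice, and they give $N_d\gg d/\sqrt{\log d}$. In the other direction one has the classical bound $N_d\leq\frac12\sqrt{d\gamma_d}\ll d$, where $\gamma_d$ is Hermite's constant. There are sharper numerical estimates for $d\leq33$, see \cite{krest}, but we know of no earlier upper bound of the form $o(d)$.

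The failure of the conjecture leaves two questions: how large is $N_d$, and which lattices take the place of $\Z^d$? We answer both for large $d$. The following is our main result, which is Theorem~\ref{thm-main} below.

\begin{thm*}
Put $\gamma_0:=1$ and
\[M_d:=\max_{1\leq m\leq d}m\,\gamma_{d-m}^{1-m/d}.\]
Then
\[N_d=\tfrac12\sqrt{M_d}+\mc{O}\big((\log d)^{7/2}\big)\]
as $d\to\infty$. In particular, $N_d\asymp d/\sqrt{\log d}$.

Moreover, if $d$ is sufficiently large, every lattice attaining $N_d$ is similar to an orthogonal sum $L\oplus\Z^k$ with $k\asymp d/\log d$. Here $L$ is well-rounded, $\lambda(L)=1$, $\mu(L)\ll(\log d)^{3/2}$, and the packing density of $L$ is at least $\exp(-\mc{O}((\log d)^4))$ times the largest density of a lattice sphere packing in $\R^{d-k}$.
\end{thm*}

Hermite's constants are known asymptotically only up to a bounded factor, and their appearance in the theorem cannot be avoided. Indeed, we show in Corollary~\ref{cor-limits} that the sequences
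\[\frac{4e\,N_d^2\log d}{d^2}\quad\text{and}\quad\frac{\gamma_d}{d}\]
have the same lower limit and the same upper limit. The classical bounds for sphere packings then give $0.073<N_d\sqrt{\log d}/d<0.097$ for large $d$. Our results are asymptotic, and they say nothing about the dimensions $11\leq d\leq23$.

The lower bound in the theorem is the construction of \cite{rsw}; what is new is the upper bound and the description of the extremal lattices. We start from the principle that a lattice which avoids a large ball has a dense sublattice, whose cosets may be replaced by the affine subspaces that they span. This goes back to Kannan and Lovász \cite{kl}. The form that we need comes from the reverse Minkowski theorem of Regev and Stephens-Davidowitz \cite{rs}, and our use of the canonical filtration to bound a covering radius follows \cite[Section 6]{rs}. This yields the main term. To reach a polylogarithmic error we prove two further facts: every short dual vector of an extremal lattice splits off an orthogonal copy of $\Z$, and a lattice without short dual vectors falls short of the covering radius of the cubic lattice by a constant factor.

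Section~\ref{sec-background} collects the facts about quotient lattices, Hermite's constants and the canonical filtration that we use. In Section~\ref{sec-first} we prove that $4N_d^2\sim M_d$, for a class of lattices which also covers Woods' original formulation of the problem. The estimates obtained there are the input for Section~\ref{sec-extremal}, where we study extremal lattices and prove the theorem.

\section{Background and set-up}
\label{sec-background}

We write $f\ll g$ or $f=\mc{O}(g)$ if $|f|\leq Cg$ for an absolute constant $C$, and $f\asymp g$ if $f\ll g\ll f$. A lattice of rank $n$ is always regarded as a lattice in its real span. Its covolume $\det\Lambda$, its covering radius $\mu(\Lambda)$ and its dual $\Lambda^*$ are taken in that space. The symbol $\oplus$ denotes an orthogonal sum.

\subsection{Quotient lattices}

It is convenient to work with
\[\rho(\Lambda):=4\mu(\Lambda)^2.\]
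Then $\rho(\Lambda_1\oplus\Lambda_2)=\rho(\Lambda_1)+\rho(\Lambda_2)$ and $\rho(\Z^m)=m$. For the zero lattice we set $\rho=0$ and $\det=1$.

A sublattice $\Lambda'\subset\Lambda$ is \textit{primitive} if it is the intersection of $\Lambda$ with a subspace. In that case the \textit{quotient} $\Lambda/\Lambda'$ is the lattice obtained by projecting $\Lambda$ orthogonally onto $(\Lambda')^\perp$. We have
\begin{equation}
\label{eqn-quotient}
\det\Lambda=\det\Lambda'\cdot\det(\Lambda/\Lambda'),\qquad(\Lambda/\Lambda')^*=\Lambda^*\cap(\Lambda')^\perp
\end{equation}
and
\begin{equation}
\label{eqn-subadd}
\rho(\Lambda)\leq\rho(\Lambda')+\rho(\Lambda/\Lambda').
\end{equation}
To see \eqref{eqn-subadd}, first approximate the projection of a given point by a point of $\Lambda/\Lambda'$, and then correct the remaining component by a vector of $\Lambda'$.

\subsection{Hermite's constants}

Hermite's constant $\gamma_n$ is the maximum of $\lambda(L)^2(\det L)^{-2/n}$ over all lattices $L$ of rank $n$. Thus
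\begin{equation}
\label{eqn-hermite}
\det L\geq\gamma_n^{-n/2}\quad\text{if $L$ has rank $n$ and }\lambda(L)\geq1,
\end{equation}
and with $\gamma_0=1$ this also holds for the zero lattice. A lattice of minimum $1$ for which equality holds is called \textit{densest}. A densest lattice is well-rounded, since otherwise one could slightly contract the orthogonal complement of its minimal vectors. The orthogonal sum of two densest lattices shows that
\begin{equation}
\label{eqn-supermult}
\gamma_{a+b}^{a+b}\geq\gamma_a^a\,\gamma_b^b\qquad(a,b\geq0).
\end{equation}
By the theorems of Minkowski and Minkowski--Hlawka,
\begin{equation}
\label{eqn-gamma-order}
1\leq\gamma_n\leq n\quad\text{and}\quad\gamma_n\gg n\qquad(n\geq1).
\end{equation}
For numerical values only, we also use the sharper bounds of Minkowski--Hlawka and Kabatiansky--Levenshtein,
\begin{equation}
\label{eqn-gamma-num}
\frac{1+o(1)}{2\pi e}\leq\frac{\gamma_n}{n}\leq\frac{1.744+o(1)}{2\pi e}.
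\end{equation}
See \cite[Chapter 1]{cs} for these facts.

\subsection{The canonical filtration}

A lattice is \textit{stable} if it has covolume $1$ and each of its sublattices, of any rank, has covolume at least $1$. By Stuhler \cite{stuhler} and Grayson \cite{grayson} (see also \cite[Section 2]{rs}), every lattice $\Lambda$ has a \textit{canonical filtration}
\[\{0\}=\Lambda_0\subset\Lambda_1\subset\cdots\subset\Lambda_s=\Lambda\]
by primitive sublattices, with the following property. There are numbers $0<\delta_1<\cdots<\delta_s$ such that $\Lambda_i/\Lambda_{i-1}$ is $\delta_i$ times a stable lattice. We denote the rank of this quotient by $d_i$, so that its covolume is $\delta_i^{d_i}$.

The one deep result that we need is the following.

\begin{thm}
\label{thm-rs}
\emph{\cite[Theorem 6.2]{rs}} Every stable lattice $L$ of rank $n$ satisfies $\mu(L)\ll\sqrt n\,\log(2n)$.
\end{thm}

From now on $d$ is a sufficiently large integer, and
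\[\ell:=\log d,\qquad\delta:=\ell^{-2}.\]

\begin{defn}
The \textit{dense part} $D(\Lambda)$ of a lattice $\Lambda$ of rank at most $d$ is the last member $\Lambda_i$ of its canonical filtration with $\delta_i\leq\delta$. If there is no such member, then $D(\Lambda):=\{0\}$.
\end{defn}

\begin{lem}
\label{lem-dense}
Let $\Lambda$ have rank at most $d$, and let $m$ be the rank of $\Lambda/D(\Lambda)$. Then
\[\det(\Lambda/D(\Lambda))\geq\delta^m\quad\text{and}\quad\rho(D(\Lambda))\ll\ell^2\sum_{\delta_i\leq\delta}d_i\delta_i^2\leq d\ell^{-2}.\]
\end{lem}

\begin{proof}
By \eqref{eqn-quotient}, the covolume of $\Lambda/D(\Lambda)$ is the product of the $\delta_i^{d_i}$ with $\delta_i>\delta$. By Theorem~\ref{thm-rs} we have $\rho(\Lambda_i/\Lambda_{i-1})\ll\ell^2d_i\delta_i^2$, and we sum these bounds using \eqref{eqn-subadd}.
\end{proof}

\subsection{The classes $\mc{W}_d$ and $\mc{K}_d$}

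We normalise the minimum rather than the covolume. Let $\mc{W}_d$ be the set of well-rounded lattices of rank $d$ and minimum $1$. For a lattice $\Lambda$ of rank $d$, put
\[\Phi(\Lambda):=\rho(\Lambda)(\det\Lambda)^{-2/d}.\]
Since $\Phi$ is invariant under scaling,
\[4N_d^2=\max_{\Lambda\in\mc{W}_d}\Phi(\Lambda).\]
The maximum exists because $\Phi$ is continuous and, by Mahler's criterion, the lattices in $\R^d$ belonging to $\mc{W}_d$ form a compact set. We call $\Lambda\in\mc{W}_d$ \textit{extremal} if it attains the maximum.

Let $\mc{K}_d$ be the set of lattices of rank $d$ and minimum $1$ that have a basis whose Gram--Schmidt vectors all have length at most $1$. We have $\mc{W}_d\subset\mc{K}_d$, as one sees by taking a basis adapted to the flag spanned by $d$ independent minimal vectors. Woods stated his conjecture for lattices with a Korkine--Zolotareff reduced basis whose first Gram--Schmidt vector is the longest (see \cite{kr10}). After scaling, these lattices belong to $\mc{K}_d$ as well.

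\begin{lem}
\label{lem-cubic-bound}
If $Q$ is a quotient of rank $m$ of a lattice in $\mc{K}_d$, then $\rho(Q)\leq m$.
\end{lem}

\begin{proof}
Let $b_1,\ldots,b_d$ be a basis as in the definition of $\mc{K}_d$, let $\pi$ be the projection defining $Q$, and let $U_j$ be the span of $\pi(b_1),\ldots,\pi(b_j)$. Since $\pi$ does not increase distances, $\pi(b_j)$ is within distance $1$ of $U_{j-1}$. Hence, for each of the $m$ indices $j$ with $U_j\neq U_{j-1}$, the rank one lattice $(Q\cap U_j)/(Q\cap U_{j-1})$ is generated by a vector of length at most $1$. Now apply \eqref{eqn-subadd}.
\end{proof}

\section{Asymptotics of $\sup\{\Phi(\Lambda)\mid\Lambda\in\mc{K}_d\}$}
\label{sec-first}

In this section we obtain the main term, with a weaker error term than the one in the theorem. The argument applies to all of $\mc{K}_d$. It also determines the order of $\rho(\Lambda)$ for an extremal lattice, which will be used repeatedly in Section~\ref{sec-extremal}.

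\subsection{The lower bound and the size of $M_d$}

The first lemma is the construction of \cite{rsw}.

\begin{lem}
\label{lem-lower}
We have $4N_d^2\geq M_d$.
\end{lem}

\begin{proof}
Let $L$ be a densest lattice of rank $d-m$, or the zero lattice if $m=d$. Then $L\oplus\Z^m$ belongs to $\mc{W}_d$, has covolume $\gamma_{d-m}^{-(d-m)/2}$, and satisfies $\rho(L\oplus\Z^m)\geq m$.
\end{proof}

\begin{lem}
\label{lem-M}
With $n(d):=d-\lfloor d/\ell\rfloor$ we have
\[(1+o(1))\frac{d\,\gamma_{n(d)}}{e\ell}\leq M_d\leq(1+o(1))\frac{d\,\gamma_d}{e\ell}.\]
In particular, $M_d\asymp d^2/\ell$.
\end{lem}

\begin{proof}
For the lower bound take $m=\lfloor d/\ell\rfloor$. By \eqref{eqn-gamma-order} we have $\log\gamma_{d-m}=\ell+\mc{O}(1)$, and so $\gamma_{d-m}^{-m/d}=e^{-1+o(1)}$.

For the upper bound, \eqref{eqn-supermult} gives
\[m\gamma_{d-m}^{1-m/d}\leq\gamma_d\cdot m\gamma_m^{-m/d}.\]
If $m\leq d\ell^{-2}$, then $m\gamma_m^{-m/d}\leq d\ell^{-2}$. Otherwise $\log\gamma_m\geq\ell'$, where $\ell'=\ell-2\log\ell-\mc{O}(1)$ does not depend on $m$. In that case $m\gamma_m^{-m/d}\leq me^{-m\ell'/d}\leq d/(e\ell')$.
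\end{proof}

\subsection{Lattices avoiding large balls}

By Lemma~\ref{lem-dense}, the dense part contributes little to the covering radius. A lattice that avoids a large ball must therefore have a quotient of large rank which is not dense. The next lemma measures the cost of such a quotient in covolume.

\begin{lem}
\label{lem-det}
Let $\Lambda\in\mc{K}_d$ have a quotient $Q$ of rank $m$ with $\det Q\geq\delta^m$. Then
\[(\det\Lambda)^{-2/d}\leq\gamma_{d-m}^{1-m/d}(\det Q)^{-2/d}\leq\gamma_{d-m}^{1-m/d}\,\ell^{4m/d}\leq d\exp\Big(-\frac{m\ell}{2d}\Big).\]
\end{lem}

\begin{proof}
Write $Q=\Lambda/\Lambda'$. The first inequality follows from \eqref{eqn-quotient} and from \eqref{eqn-hermite} applied to $\Lambda'$, and the second from the hypothesis on $Q$. For the third we use $\gamma_{d-m}\leq d$ and $\ell^4\leq d^{1/2}$.
\end{proof}

\begin{prop}
\label{prop-first}
If $\Lambda\in\mc{K}_d$ and $\Phi(\Lambda)\geq M_d$, then $\rho(\Lambda)\asymp d/\ell$. Furthermore,
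\[M_d\leq4N_d^2\leq\sup_{\Lambda\in\mc{K}_d}\Phi(\Lambda)\leq\Big(1+\mc{O}\Big(\frac{\log\ell}{\ell}\Big)\Big)M_d.\]
\end{prop}

\begin{proof}
Let $\Lambda\in\mc{K}_d$ satisfy $\Phi(\Lambda)\geq M_d$, let $m$ be the rank of $\Lambda/D(\Lambda)$, and put $x:=m\ell/d$. By \eqref{eqn-subadd} and Lemmas~\ref{lem-dense} and~\ref{lem-cubic-bound},
\begin{equation}
\label{eqn-rho-m}
\rho(\Lambda)\leq m+\mc{O}(d\ell^{-2}).
\end{equation}
Together with Lemmas~\ref{lem-M} and~\ref{lem-det}, this gives
\[\frac{d^2}{\ell}\ll\Phi(\Lambda)\ll\frac{d^2}{\ell}\,(x+\ell^{-1})e^{-x/2}.\]
As $d$ is large, it follows that $x\asymp1$, that is, $m\asymp d/\ell$. Now \eqref{eqn-rho-m} shows that $\rho(\Lambda)\ll d/\ell$. On the other hand $(\det\Lambda)^{-2/d}\leq d$, so $\rho(\Lambda)\geq M_d/d\gg d/\ell$.

Finally, inserting $m\asymp d/\ell$ in \eqref{eqn-rho-m} and Lemma~\ref{lem-det}, we find that
\[\Phi(\Lambda)\leq\big(1+\mc{O}(\ell^{-1})\big)\,m\,\gamma_{d-m}^{1-m/d}\,\ell^{4m/d}\leq\Big(1+\mc{O}\Big(\frac{\log\ell}{\ell}\Big)\Big)M_d.\]
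The remaining inequalities follow from Lemma~\ref{lem-lower} and $\mc{W}_d\subset\mc{K}_d$.
\end{proof}

\section{Asymptotics of $N_d$ and the extremal lattices}
\label{sec-extremal}

Throughout this section $\Lambda\in\mc{W}_d$ is extremal. By Proposition~\ref{prop-first},
\begin{equation}
\label{eqn-apriori}
\Phi(\Lambda)\geq M_d\quad\text{and}\quad\rho(\Lambda)\asymp d/\ell.
\end{equation}
We first split off a cubic lattice from $\Lambda$. We then bound the covering radius of the remaining summand in terms of its failure to be densest, and conversely. The two bounds together force both quantities to be small.

\subsection{Short dual vectors}

\begin{lem}
\label{lem-split}
If $w\in\Lambda^*$ and $0<|w|^2<4/3$, then $|w|=1$ and $w\in\Lambda$.
\end{lem}

\begin{proof}
For every minimal vector $v$ of $\Lambda$ we have $|\langle v,w\rangle|\leq|w|<2$, so that $\langle v,w\rangle\in\{0,\pm1\}$. Since the minimal vectors span $\R^d$, we can fix one of them, $v$, with $\langle v,w\rangle=1$. In particular, $u:=|w|^{-2}$ lies in $(3/4,1]$.

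A unit vector whose inner product with $w$ is $1$ has the form $uw+z$, where $z\perp w$ and $|z|^2=1-u<1/4$. Any two such vectors are at distance less than $1$. Hence $\pm v$ are the only minimal vectors of $\Lambda$ outside $\Lambda_w:=\Lambda\cap w^\perp$. It follows that $\Lambda_w\in\mc{W}_{d-1}$, and therefore
\[\Lambda^+:=\Lambda_w\oplus\Z\in\mc{W}_d.\]

The quotient $\Lambda/\Lambda_w$ is generated by a vector of length $\sqrt u$. By \eqref{eqn-quotient} and \eqref{eqn-subadd},
\[\det\Lambda=\sqrt u\,\det\Lambda^+,\qquad\rho(\Lambda^+)=\rho(\Lambda_w)+1\geq\rho(\Lambda)+1-u.\]
Since $\Phi(\Lambda^+)\leq\Phi(\Lambda)$, Bernoulli's inequality gives
\[\rho(\Lambda)+1-u\leq\rho(\Lambda)u^{-1/d}\leq\rho(\Lambda)+\frac{\rho(\Lambda)}{ud}(1-u).\]
By \eqref{eqn-apriori} we have $\rho(\Lambda)<3d/4<ud$, so this forces $u=1$. Then $|w|=1$ and $w=v$.
\end{proof}

\begin{prop}
\label{prop-split}
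Up to an isometry, $\Lambda=L\oplus\Z^k$, where $k\ll d/\ell$, $L\in\mc{W}_{d-k}$ and $\lambda(L^*)^2\geq4/3$.
\end{prop}

\begin{proof}
Choose a decomposition $\Lambda=L\oplus\Z^k$ with $k\geq0$ as large as possible. Then $k\leq\rho(\Lambda)\ll d/\ell$. Each minimal vector of an orthogonal sum lies in one of the summands, so $L\in\mc{W}_{d-k}$. Suppose that $w\in L^*\subset\Lambda^*$ satisfies $0<|w|^2<4/3$. By Lemma~\ref{lem-split}, $w$ is a unit vector in $L\cap L^*$. But then $L=(L\cap w^\perp)\oplus\Z w$, contrary to the choice of $k$.
\end{proof}

\subsection{Lattices without short dual vectors}

We next improve Lemma~\ref{lem-cubic-bound} by a constant factor for the quotients of $L$. The proof uses randomised rounding, in the sense of Raghavan and Thompson \cite{rt}, after a random perturbation of the point to be approximated. Because the rounding is unbiased, no assumption on the angles between the spanning vectors is needed.

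\begin{prop}
\label{prop-gap}
Let $Q$ be a lattice of rank $r$ which contains $r$ linearly independent vectors of length at most $1$, and suppose that $\lambda(Q^*)^2\geq4/3$. Then
\[\rho(Q)\leq(1-c_0)r,\qquad\text{where }c_0:=3/4096.\]
\end{prop}

We write $\norm{t}$ for the distance from $t\in\R$ to the nearest integer.

\begin{lem}
\label{lem-gauss}
Let $Z$ be a standard Gaussian variable and let $\tau:=1/32$. Then $\E\norm{c+\tau Z}^2\geq\frac{15}{16}\tau^2$ for every $c\in\R$.
\end{lem}

\begin{proof}
We may assume that $|c|\leq1/2$. Let $A$ be the event $|Z|\leq4$, on which $|\tau Z|\leq1/8$. If $|c|\leq1/4$, then $\norm{c+\tau Z}=|c+\tau Z|$ on $A$, and $\E(Z1_A)=0$. If $|c|>1/4$, then $\norm{c+\tau Z}\geq1/8\geq|\tau Z|$ on $A$. In both cases
\[\E\norm{c+\tau Z}^2\geq\tau^2\,\E(Z^21_A)\geq\tau^2\big(1-4^{-4}\,\E Z^6\big)=\tau^2\Big(1-\frac{15}{256}\Big)\geq\frac{15}{16}\tau^2.\qedhere\]
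\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-gap}]
Identify the span of $Q$ with $\R^r$. Let $v_1,\ldots,v_r\in Q$ be independent vectors of length at most $1$, let $Q_0\subset Q$ be the lattice that they generate, and let $w_1,\ldots,w_r$ be the dual basis.

Given $z=\sum_ic_iv_i$, so that $c_i=\langle z,w_i\rangle$, define a random point $R(z):=\sum_in_iv_i$ of $Q_0$ as follows. The $n_i$ are independent, and $n_i$ equals $\lfloor c_i\rfloor+1$ with probability $\{c_i\}$ and $\lfloor c_i\rfloor$ otherwise. Then $n_i$ has mean $c_i$ and variance $\{c_i\}(1-\{c_i\})=\frac14-\norm{c_i-\frac12}^2$. Hence
\begin{equation}
\label{eqn-rounding}
\E R(z)=z,\qquad\E|R(z)-z|^2\leq\frac r4-\sum_{i=1}^r\norm{\langle z,w_i\rangle-\tfrac12}^2.
\end{equation}

Now fix $x\in\R^r$. Let $g$ be uniformly distributed on a set of representatives of the cosets of $Q_0$ in $Q$. Let $\xi$ be an independent centred Gaussian vector with covariance matrix $c_0I$. Put
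\[z:=x+\xi-g,\qquad y:=g+R(z)\in Q,\qquad X_i:=\langle z,w_i\rangle-\tfrac12.\]
We have $y-x=\xi+(R(z)-z)$, and the second term has mean zero conditionally on $\xi$ and $g$. So \eqref{eqn-rounding} gives
\begin{equation}
\label{eqn-expected}
\E|y-x|^2\leq c_0r+\frac r4-\sum_{i=1}^r\E\norm{X_i}^2.
\end{equation}

We claim that $\E\norm{X_i}^2\geq\frac54c_0$ for every $i$. Suppose first that $w_i\in Q^*$. Then $\langle\xi,w_i\rangle$ is a centred Gaussian variable of variance $c_0|w_i|^2\geq\frac43c_0=\tau^2$. Thus $X_i$ has the law of $C+\tau Z$, with $Z$ a standard Gaussian variable and $C$ independent of $Z$. By Lemma~\ref{lem-gauss} we get $\E\norm{X_i}^2\geq\frac{15}{16}\tau^2=\frac54c_0$.

Suppose next that $w_i\notin Q^*$. Then $\langle g,w_i\rangle$ is uniformly distributed, modulo $1$, on a finite subgroup of $\R/\Z$ of some order $q\geq2$. This subgroup contains $\theta:=\lfloor q/2\rfloor/q\in[\frac13,\frac12]$, so $X_i$ and $X_i+\theta$ have the same law modulo $1$. From $\norm{X_i}+\norm{X_i+\theta}\geq\frac13$ we get $\norm{X_i}^2+\norm{X_i+\theta}^2\geq\frac1{18}$, and hence $\E\norm{X_i}^2\geq\frac1{36}\geq\frac54c_0$.

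The claim and \eqref{eqn-expected} show that $\E|y-x|^2\leq(1-c_0)r/4$. As $x$ was arbitrary, the proposition follows.
\end{proof}

\subsection{The summand $L$}

Write $\Lambda=L\oplus\Z^k$ as in Proposition~\ref{prop-split}, and put $n:=d-k$. Define $G\geq0$ by
\begin{equation}
\label{eqn-G}
\det L=e^G\gamma_n^{-n/2}.
\end{equation}
Thus $e^{-G}$ is the ratio of the packing density of $L$ to that of a densest lattice of rank $n$. Our first lemma shows that $\rho(L)$ is controlled by the dense part of $L$. The reason is that any larger contribution from the quotient could be improved upon by further copies of $\Z$.

\begin{lem}
\label{lem-L-1}
We have $\rho(L)\ll\rho(D(L))$ and $k\asymp d/\ell$.
\end{lem}

\begin{proof}
Let $Q:=L/D(L)$, let $r$ be its rank, and put $m:=k+r$. The projections of the minimal vectors of $L$ have length at most $1$, and $r$ of them are linearly independent. Moreover $Q^*\subset L^*$ by \eqref{eqn-quotient}. So Proposition~\ref{prop-gap} and \eqref{eqn-subadd} give
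\begin{equation}
\label{eqn-rho-L}
\rho(L)\leq\rho(D(L))+(1-c_0)r,
\end{equation}
which is also true if $r=0$. Equivalently, $\rho(\Lambda)\leq m-c_0r+\rho(D(L))$. In particular $m\geq1$, by \eqref{eqn-apriori} and Lemma~\ref{lem-dense}.

The quotient $\Lambda/D(L)=Q\oplus\Z^k$ has rank $m$ and covolume at least $\delta^r\geq\delta^m$, so Lemma~\ref{lem-det} applies to it. By \eqref{eqn-apriori} and Lemma~\ref{lem-M} we have $(\det\Lambda)^{-2/d}\gg d$. The last bound in Lemma~\ref{lem-det} therefore shows that $m\ll d/\ell$. The first bound in that lemma gives
\[m\gamma_{d-m}^{1-m/d}\leq M_d\leq\Phi(\Lambda)\leq\big(m-c_0r+\rho(D(L))\big)\,\gamma_{d-m}^{1-m/d}\,\ell^{4r/d}.\]
Since $\ell^{-4r/d}\geq1-4r(\log\ell)/d$, we conclude that
\[c_0r\leq\rho(D(L))+\frac{4m\log\ell}{d}\,r=\rho(D(L))+\mc{O}\Big(\frac{\log\ell}{\ell}\Big)r.\]
For large $d$ this means that $r\ll\rho(D(L))$, and the first claim follows from \eqref{eqn-rho-L}. By Lemma~\ref{lem-dense} we now have $\rho(L)\ll d\ell^{-2}$, so $k=\rho(\Lambda)-\rho(L)\asymp d/\ell$.
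\end{proof}

\begin{lem}
\label{lem-L-2}
We have $G\ll\ell\,\rho(L)$.
\end{lem}

\begin{proof}
By \eqref{eqn-apriori} and \eqref{eqn-G},
\begin{equation}
\label{eqn-Phi-exact}
k\gamma_n^{n/d}\leq M_d\leq\Phi(\Lambda)=(k+\rho(L))\,\gamma_n^{n/d}e^{-2G/d}.
\end{equation}
Hence $2G/d\leq\log(1+\rho(L)/k)\leq\rho(L)/k$, and $k\asymp d/\ell$ by Lemma~\ref{lem-L-1}.
\end{proof}

\begin{lem}
\label{lem-L-3}
We have $\rho(D(L))\ll\ell^3+\ell^{-2}G$.
\end{lem}

\begin{proof}
Let $L_0\subset\cdots\subset L_s$ be the canonical filtration of $L$, with its numbers $d_i$ and $\delta_i$. Let $t_i:=d_i+\cdots+d_s$ be the rank of $L/L_{i-1}$, and put $t_{s+1}:=0$. The $\delta_j$ increase, so $\det(L/L_{i-1})\geq\delta_i^{t_i}$. By \eqref{eqn-hermite} and \eqref{eqn-supermult},
\[\det L_{i-1}\geq\gamma_{n-t_i}^{-(n-t_i)/2}\geq\gamma_n^{-n/2}\gamma_{t_i}^{t_i/2}.\]
Multiplying these two bounds and comparing with \eqref{eqn-G}, we get
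\[\delta_i^2\leq e^{2G/t_i}\gamma_{t_i}^{-1}.\]
If $t_i\geq G$, then $\delta_i^2\ll1/t_i$ by \eqref{eqn-gamma-order}. Since $d_i=t_i-t_{i+1}$, it follows that
\[\sum_{t_i\geq G}d_i\delta_i^2\ll\sum_{i=1}^s\frac{t_i-t_{i+1}}{t_i}\leq\sum_{j=1}^n\frac1j\ll\ell.\]
The indices with $t_i<G$ form a final segment of $\{1,\ldots,s\}$, so the sum of their ranks $d_i$ is at most $G$. Those among them with $\delta_i\leq\delta$ therefore contribute at most $G\delta^2=G\ell^{-4}$ to $\sum_id_i\delta_i^2$. Now apply Lemma~\ref{lem-dense}.
\end{proof}

\subsection{Proof of the main result}

\begin{thm}
\label{thm-main}
We have $N_d=\frac12\sqrt{M_d}+\mc{O}((\log d)^{7/2})$, and $N_d\asymp d/\sqrt{\log d}$. For all sufficiently large $d$, every extremal lattice is isometric to $L\oplus\Z^k$, where $k\asymp d/\log d$, $L\in\mc{W}_{d-k}$,
\[\mu(L)\ll(\log d)^{3/2}\quad\text{and}\quad\det L\leq\exp\big(\mc{O}((\log d)^4)\big)\,\gamma_{d-k}^{-(d-k)/2}.\]
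\end{thm}

\begin{proof}
The decomposition and the size of $k$ are given by Proposition~\ref{prop-split} and Lemma~\ref{lem-L-1}. By Lemmas~\ref{lem-L-1}, \ref{lem-L-3} and~\ref{lem-L-2}, in this order,
\[\rho(L)\ll\rho(D(L))\ll\ell^3+\ell^{-2}G\ll\ell^3+\ell^{-1}\rho(L).\]
For large $d$ the last term can be absorbed in the left hand side. Thus $\rho(L)\ll\ell^3$, and then $G\ll\ell^4$ by Lemma~\ref{lem-L-2}. These are the stated bounds for $L$. Finally, \eqref{eqn-Phi-exact} gives
\[M_d\leq4N_d^2\leq\Big(1+\frac{\rho(L)}{k}\Big)k\gamma_n^{n/d}\leq\Big(1+\mc{O}\Big(\frac{\ell^4}{d}\Big)\Big)M_d.\]
We take square roots and recall from Lemma~\ref{lem-M} that $\sqrt{M_d}\asymp d\ell^{-1/2}$.
\end{proof}

\begin{cor}
\label{cor-limits}
Let $a_d:=4e\,N_d^2(\log d)/d^2$. Then
\[\liminf_{d\to\infty}a_d=\liminf_{d\to\infty}\frac{\gamma_d}{d}\quad\text{and}\quad\limsup_{d\to\infty}a_d=\limsup_{d\to\infty}\frac{\gamma_d}{d}.\]
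In particular, $0.073<N_d\sqrt{\log d}/d<0.097$ for all sufficiently large $d$.
\end{cor}

\begin{proof}
Since $n(d)\sim d$, Theorem~\ref{thm-main} and Lemma~\ref{lem-M} give
\[(1+o(1))\frac{\gamma_{n(d)}}{n(d)}\leq a_d\leq(1+o(1))\frac{\gamma_d}{d}.\]
For large $d$ we have $n(d+1)-n(d)\in\{0,1\}$, so $n(d)$ takes every large integer value. The two outer sequences thus have the same lower limit and the same upper limit. The numerical bounds follow from \eqref{eqn-gamma-num}, because $(8\pi e^2)^{-1/2}=0.0733\ldots$ and $(1.744/(8\pi e^2))^{1/2}=0.0969\ldots$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{chenxu} H.~Chen and L.~Xu, \textit{Counterexamples to the Woods conjecture in dimensions $d\geq24$}, J. Théor. Nombres Bordeaux, 31 (2019), pp.~723--726.

\bibitem{cs} J.~H. Conway and N.~J.~A. Sloane, \textit{Sphere Packings, Lattices and Groups}, 3rd ed., Springer, New York, 1999.

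\bibitem{grayson} D.~R. Grayson, \textit{Reduction theory using semistability}, Comment. Math. Helv., 59 (1984), pp.~600--634.

\bibitem{hrs7} R.~J. Hans-Gill, M.~Raka and R.~Sehmi, \textit{On conjectures of Minkowski and Woods for $n=7$}, J. Number Theory, 129 (2009), pp.~1011--1033.

\bibitem{hrs8} R.~J. Hans-Gill, M.~Raka and R.~Sehmi, \textit{On conjectures of Minkowski and Woods for $n=8$}, Acta Arith., 147 (2011), pp.~337--385.

\bibitem{kl} R.~Kannan and L.~Lovász, \textit{Covering minima and lattice-point-free convex bodies}, Ann. of Math. (2), 128 (1988), pp.~577--602.

\bibitem{krest} L.~Kathuria and M.~Raka, \textit{Refined estimates on conjectures of Woods and Minkowski}, arXiv:1501.03277.

\bibitem{kr9} L.~Kathuria and M.~Raka, \textit{On conjectures of Minkowski and Woods for $n=9$}, Proc. Indian Acad. Sci. Math. Sci., 126 (2016), pp.~501--548.

\bibitem{kr10} L.~Kathuria and M.~Raka, \textit{On conjectures of Minkowski and Woods for $n=10$}, arXiv:2009.09992.

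\bibitem{mcmullen} C.~T. McMullen, \textit{Minkowski's conjecture, well-rounded lattices and topological dimension}, J. Amer. Math. Soc., 18 (2005), pp.~711--734.

\bibitem{rt} P.~Raghavan and C.~D. Thompson, \textit{Randomized rounding: a technique for provably good algorithms and algorithmic proofs}, Combinatorica, 7 (1987), pp.~365--374.

\bibitem{rsw} O.~Regev, U.~Shapira and B.~Weiss, \textit{Counterexamples to a conjecture of Woods}, Duke Math. J., 166 (2017), pp.~2443--2446; arXiv:1604.07644.

\bibitem{rs} O.~Regev and N.~Stephens-Davidowitz, \textit{A reverse Minkowski theorem}, Ann. of Math. (2), 199 (2024), pp.~1--49; arXiv:1611.05979.

\bibitem{stuhler} U.~Stuhler, \textit{Eine Bemerkung zur Reduktionstheorie quadratischer Formen}, Arch. Math. (Basel), 27 (1976), pp.~604--610.

\bibitem{woods} A.~C. Woods, \textit{Covering six space with spheres}, J. Number Theory, 4 (1972), pp.~157--180.

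\end{thebibliography}

\section*{Index of notation}

Each symbol is listed with the section in which it is introduced.

\begin{center}
\begin{longtable}{llr}
$c_0$ & $3/4096$ & 4.2\\
$D(\Lambda)$ & the dense part of $\Lambda$ & 2.3\\
$d_i,\ \delta_i$ & ranks and scales in a canonical filtration & 2.3\\
$G$ & $\log(\gamma_n^{n/2}\det L)$ & 4.3\\
$\mc{K}_d$ & minimum $1$, with a basis of Gram--Schmidt lengths at most $1$ & 2.4\\
$L,\ k$ & an extremal lattice is $L\oplus\Z^k$ & 4.1\\
$\ell,\ \delta$ & $\log d$ and $\ell^{-2}$ & 2.3\\
$M_d$ & $\max_m m\gamma_{d-m}^{1-m/d}$ & 1\\
$N_d$ & largest covering radius of a well-rounded unimodular lattice & 1\\
$\mc{W}_d$ & well-rounded lattices of rank $d$ and minimum $1$ & 2.4\\
$\gamma_n$ & Hermite's constant & 2.2\\
$\lambda(\Lambda),\ \mu(\Lambda)$ & minimum and covering radius & 1\\
$\rho(\Lambda)$ & $4\mu(\Lambda)^2$ & 2.1\\
$\Phi(\Lambda)$ & $\rho(\Lambda)(\det\Lambda)^{-2/d}$ & 2.4\\
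$\norm{t}$ & distance from $t$ to the nearest integer & 4.2\\
\end{longtable}
\end{center}

\end{document}
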